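\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\IP}[1]{\langle #1\rangle}

\begin{document}

\title{Quantitative Bott periodicity and the K-area of spheres in bounded rank}
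\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Bott class of $S^{2n}$ is carried by a bundle of rank $n$, but its standard geometric representative has rank $2^{n-1}$. We determine which ranks are compatible with bounded geometry. For $n\le N\le 2^{n-1}$, we bound the least curvature of a nontrivial bundle of rank $N$ over the unit sphere $S^{2n}$ above and below by fixed powers of $n/\log (2N)$, and we do the same for the least Lipschitz constant of a noncontractible map $S^{2n-1}\to\U(N)$. In particular, these quantities stay bounded as $n\to\infty$ if and only if $N$ grows exponentially. The lower bounds follow from a pointwise estimate for Chern character forms and their transgressions. Among the applications is an exponential lower bound on the size of noncontractible polynomial maps of any fixed degree from spheres to unitary groups.
\end{abstract}

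\noindent MSC classification 2020: 53C23, 55R45, 57R20, 15A66.

\tableofcontents

\section{Introduction}

Bott's theorem says that $\pi_{2n-1}(\U(N))=\Z$ as soon as $N\geq n$ \cite{Bott58,Bott59}. Equivalently, $S^{2n}$ carries a complex vector bundle of rank $n$ with nonzero top Chern class. The representatives used in geometry are much larger. They come from Clifford modules \cite{ABS} and have size $2^{n-1}$. In return they are very regular: in every dimension, Clifford multiplication is a $1$-Lipschitz map $S^{2n-1}\to\U(2^{n-1})$, and the half-spinor bundle of the unit sphere has curvature of norm $\frac12$.

This regularity is what makes these bundles useful in the study of scalar curvature \cite{GL80,Llarull}. Gromov turned it into an invariant, the \emph{K-area}, which is the reciprocal of the least curvature of a bundle with a nonzero Chern number \cite{Gromov96}. The rank of the bundle is unrestricted in his definition, and the Lichnerowicz formula then shows that no bundle over the round sphere does better than the spinors. The problem we address is how much of the rank is needed. Can the Bott class be represented, with curvature or Lipschitz constant bounded independently of $n$, in a rank which is polynomial in $n$, or at least subexponential?

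The classical tools only treat the two ends of the range. The Dirac operator estimate does not see the rank. Chern--Weil theory shows that a nontrivial bundle of rank $N$ and curvature at most $\kappa$ satisfies $2N\kappa^n\geq1$, which is sharp for spinors but says nothing once $\kappa\geq 1$. When $N=n$, the first column of a generator has degree $\pm(n-1)!$, which forces a Lipschitz constant of order at least $\sqrt n$. Explicit generators in $\U(n)$ are known \cite{Toda,Suslin,PR}, but these works do not estimate how their Lipschitz constants grow with $n$. We know of no earlier result which rules out bounded geometry in rank $n^2$.

In this paper we show that exponential rank is necessary, and that any exponential rate is sufficient. The relevant parameter is $u=n/\log(2N)$. If $\Lip(n,N)$ and $\kappa(n,N)$ denote the least Lipschitz constant and the least curvature in rank $N$ (Definition \ref{def:invariants}), we prove in Theorem \ref{theo:main} that
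\[
c\,u^{1/4}\le \Lip(n,N)\le C\,u^2\log^2(2u),\qquad
c\,u^{1/2}\le \kappa(n,N)\le C\,u^4\log^4(2u)
\]
for all $n\le N\le 2^{n-1}$, with absolute constants $c,C>0$. This answers the question above (Corollary \ref{cor:dichotomy}), although we do not determine the optimal exponents. For the lower bounds we use a quadratic kernel on two copies of a Clifford module to estimate exterior products (Lemma \ref{lem:kernel}), and deduce a pointwise improvement of the Chern--Weil estimate which holds on every manifold (Theorem \ref{theo:trace}). For the upper bounds we construct a generator of $\pi_{2n-1}(\U(n))$ with Lipschitz constant at most $80n^2$ (Theorem \ref{theo:generator}) and take joins. The last section contains examples, including polynomial maps and gapped families of Hermitian matrices.

\section{Degree, Lipschitz constants and curvature}

In this section we fix our norms, recall the topological facts we need and define the two quantities to be estimated. All spheres are round of radius one, logarithms are natural, and $\|\cdot\|$ denotes the operator norm of a matrix. Signs depending on orientations will play no role.

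\begin{definition}
Let $\Omega$ be a $p$-form on a Euclidean vector space with values in $N\times N$ complex matrices. Its \emph{norm} is
\[
\|\Omega\|=\sup\{\|\Omega(v_1,\dots,v_p)\| : v_1,\dots,v_p\text{ orthonormal}\}.
\]
A map $g$ from a metric space to matrices is \emph{$L$-Lipschitz} if $\|g(x)-g(y)\|\le L\operatorname{dist}(x,y)$ for all $x$ and $y$.
\end{definition}

If $E$ is a Hermitian bundle with a unitary connection of curvature $R$ over a closed oriented manifold $M^{2n}$, we write
\[
\ch_n(E)=\frac{1}{n!}\int_M\tr\Big(\frac{iR}{2\pi}\Big)^{n}.
\]
Transgression gives the corresponding invariant of a smooth map $g\colon S^{2n-1}\to\GL(N,\C)$, its \emph{degree}:
\begin{equation}\label{eq:degree}
\deg g=\frac{(n-1)!}{(2n-1)!\,(2\pi i)^n}\int_{S^{2n-1}}\tr\theta^{2n-1},\qquad \theta=g^{-1}dg.
\end{equation}
We use Bott periodicity in the following form.

\begin{theorem}[\cite{Bott58,Bott59,ABS,BS}]\label{theo:bott}
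The degree is an integer and a homotopy invariant. For $N\geq n$ it defines an isomorphism $\pi_{2n-1}(\U(N))\to\Z$, and the bundle $E\to S^{2n}$ with clutching function $g$ has $\ch_n(E)=\pm\deg g$. Further, the exterior product $K(\R^{2a})\otimes K(\R^{2b})\to K(\R^{2a+2b})$ in compactly supported K-theory multiplies degrees, up to sign.
\end{theorem}

\begin{definition}\label{def:invariants}
Let $N\geq n$. We denote by $\Lip(n,N)$ the infimum of the Lipschitz constants of noncontractible maps $S^{2n-1}\to\U(N)$. We denote by $\kappa(n,N)$ the infimum of $\sup_{S^{2n}}\|R\|$ over all unitary connections on nontrivial Hermitian bundles of rank $N$ over $S^{2n}$.
\end{definition}

So $1/\kappa(n,N)$ is the K-area of $S^{2n}$ computed with bundles of rank $N$. Both quantities are nonincreasing in $N$, as one sees by adding trivial summands.

In the definition of $\Lip(n,N)$ we may restrict to smooth maps. Indeed, convolution over $\mathrm{SO}(2n)$ approximates an $L$-Lipschitz map uniformly by smooth $L$-Lipschitz matrix-valued maps, and we can return to $\U(N)$ by polar decomposition. At a unitary matrix $U$ the derivative of this retraction is $X\mapsto\frac12(X-UX^*U)$, which has norm one, so the Lipschitz constant increases by an arbitrarily small amount.

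\begin{example}[Spinors]\label{ex:spinors}
Clifford multiplication $\mathbb S^+\to \mathbb S^-$ by vectors in $\R^{2n}$ gives a $1$-Lipschitz map $S^{2n-1}\to\U(2^{n-1})$ of degree $\pm1$ \cite{ABS}. The half-spinor bundle of $S^{2n}$ has $\ch_n=\pm1$ and $\|R\|=\frac12$. Conversely, if $\ch_n(E)\ne0$ there is a harmonic spinor with values in $E$, and the Lichnerowicz formula gives $\frac14\,2n(2n-1)\le\binom{2n}{2}\sup\|R\|$ \cite{GL80,Gromov96}. Hence $\Lip(n,N)\le1$ and $\kappa(n,N)=\frac12$ for $N\geq2^{n-1}$.
\end{example}

The range left to study is therefore $n\le N\le 2^{n-1}$. The clutching construction lets us pass from maps to bundles.

\begin{lemma}\label{lem:clutching}
If $g\colon S^{2n-1}\to\U(N)$ is smooth and $L$-Lipschitz, the bundle over $S^{2n}$ with clutching function $g$ has a unitary connection with $\|R\|\le L+L^2$.
\end{lemma}

\begin{proof}
Let $\rho\in[0,\pi]$ be the distance to the north pole, so that the metric is $d\rho^2+\sin^2\!\rho\;ds^2_{S^{2n-1}}$. Choose a smooth function $\phi(\rho)$ equal to $0$ for $\rho\le\pi/4$ and to $1$ for $\rho\geq3\pi/4$, with $0\le\phi'\le1/\sqrt2$. The connection $d+\phi\,\theta$ is trivial near the north pole, and near the south pole it is the gauge transform of the trivial connection by $g$. So it defines a connection on the required bundle. Since $d\theta=-\theta\wedge\theta$, its curvature is
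\[
R=\phi'\,d\rho\wedge\theta-\phi(1-\phi)\,\theta\wedge\theta .
\]
On the support of $R$ we have $\sin\rho\geq1/\sqrt2$, so $\|\theta\|\le\sqrt2L$ there. Hence the first term has norm at most $L$ and the second has norm at most $\frac14\cdot2\cdot2L^2$.
\end{proof}

\section{Lower bounds}

Let $\Omega$ be a matrix-valued $p$-form and let $k$ be a multiple of $p$. The value of $\Omega^{k/p}$ on $k$ orthonormal vectors is a signed sum of $k!/(p!)^{k/p}$ products of values of $\Omega$. Therefore
\begin{equation}\label{eq:naive}
\|\Omega^{k/p}\|\le k!\,\lambda^k,\qquad\text{where }\lambda=\Big(\frac{\|\Omega\|}{p!}\Big)^{1/p}.
\end{equation}
This is the usual Chern--Weil estimate, and it is an equality for spinors. In this section we show that, for small matrices, most of the terms in top degree must cancel.

\subsection{Clifford monomials and exterior products}

Give $\wedge^\bullet\C^m$ the Hermitian norm $|\cdot|$ for which the monomials $e_I$ are orthonormal. Let $\gamma_j$ be the sum of exterior multiplication by $e_j$ and its adjoint. The $\gamma_j$ are anticommuting self-adjoint involutions. For $I=\{i_1<\dots<i_k\}$ we put $\gamma_I=\gamma_{i_1}\cdots\gamma_{i_k}$, so that
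\begin{equation}\label{eq:adjoint}
\gamma_I^*=(-1)^{k(k-1)/2}\gamma_I .
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $\psi\in\wedge^\bullet\C^m$ be a unit vector and let $W_k=\sum_{|I|=k}|\IP{\psi,\gamma_I\psi}|^2$. For every real $s$,
\[
\Big(\sum_{k\text{ even}}W_ks^k\Big)^2+\Big(\sum_{k\text{ odd}}W_ks^k\Big)^2\le(1+s^2)^m .
\]
In particular, $W_k\le(em/k)^{k/2}$ for $1\le k\le m$.
\end{lemma}

\begin{proof}
On the ordinary, ungraded, tensor product $\wedge^\bullet\C^m\otimes\wedge^\bullet\C^m$, the operators $\gamma_j\otimes\gamma_j$ are commuting self-adjoint involutions. Let $F=\sum_j\gamma_j\otimes\gamma_j$ and write $s=\tan t$ with $|t|<\pi/2$. Then
\[
(1+s^2)^{m/2}\,e^{itF}=\prod_{j=1}^m(1+is\,\gamma_j\otimes\gamma_j)=\sum_I(is)^{|I|}\,\gamma_I\otimes\gamma_I .
\]
By \eqref{eq:adjoint}, for $|I|=k$ we have $\IP{\psi,\gamma_I\psi}^2=(-1)^{k(k-1)/2}|\IP{\psi,\gamma_I\psi}|^2$. The number $i^k(-1)^{k(k-1)/2}=i^{k^2}$ equals $1$ for even $k$ and $i$ for odd $k$. Hence
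\[
(1+s^2)^{m/2}\,\IP{\psi\otimes\psi,\,e^{itF}(\psi\otimes\psi)}=\sum_{k\text{ even}}W_ks^k+i\sum_{k\text{ odd}}W_ks^k .
\]
The first claim follows because $e^{itF}$ is unitary. For $s>0$ all the summands are nonnegative, so $W_k\le s^{-k}(1+s^2)^{m/2}$. Taking $s^2=k/m$ gives the second claim.
\end{proof}

\begin{remark}
The operator $F$ is the one Bravyi used to characterise fermionic Gaussian states \cite{Bravyi}. Its exponential is a Clifford version of the quadratic kernel which pairs two sets of odd generators in T-duality \cite{BEM,Cav}. The positivity used above is of the same kind as that of the shadow enumerators in coding theory \cite{Rains}. For fixed $k$, bounds of order $m^{k/2}$ of this type go back to Yang's work on fermionic density matrices \cite{Yang}, and they have been studied through the Lov\'asz theta function in \cite{HO,ACKK,Linz}. We need a bound which remains effective when $k$ is proportional to $m$.
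\end{remark}

\begin{lemma}\label{lem:wedge}
If $\alpha\in\wedge^k\C^m$ with $1\le k\le m$, and $\beta\in\wedge^l\C^m$, then
\[
|\alpha\wedge\beta|\le\sqrt2\,\Big(\frac{em}{k}\Big)^{k/4}|\alpha|\,|\beta| .
\]
\end{lemma}

\begin{proof}
Write $\alpha=\sum\alpha_Ie_I$ and $c(\alpha)=\sum\alpha_I\gamma_I$. The form $\alpha\wedge\beta$ is the component of degree $k+l$ of $c(\alpha)\beta$, so it is enough to bound $\|c(\alpha)\|$. If $\alpha$ is real, then $c(\alpha)$ is self-adjoint or skew-adjoint by \eqref{eq:adjoint}. The Cauchy--Schwarz inequality and Lemma \ref{lem:kernel} then give
\[
\|c(\alpha)\|=\sup_{|\psi|=1}|\IP{\psi,c(\alpha)\psi}|\le(em/k)^{k/4}|\alpha| .
\]
For complex $\alpha$, use $|\mathrm{Re}\,\alpha|+|\mathrm{Im}\,\alpha|\le\sqrt2\,|\alpha|$.
\end{proof}

\subsection{Traces of matrix-valued forms}

To estimate a top power of $\Omega$ we cut it into blocks of degree about $\log N$. Inside each block we use \eqref{eq:naive}, and between blocks we use Lemma \ref{lem:wedge}. The blocks are long enough to absorb the cost of summing over matrix indices. From now on,
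\[
C_0=3e^9<25000 .
\]

\begin{theorem}\label{theo:trace}
Let $p\in\{1,2\}$ divide $m$, and let $\Omega$ be a $p$-form on $\R^m$ with values in $N\times N$ complex matrices, where $N\le2^m$. Then
\[
\big|\tr\Omega^{m/p}\big|\le m!\,\Big(\frac{\|\Omega\|}{p!}\Big)^{m/p}\Big(\frac{C_0\log(2N)}{m}\Big)^{m/4}.
\]
\end{theorem}

\begin{proof}
Let $\lambda$ be as in \eqref{eq:naive} and let $k$ be the least even integer with $k\geq\log(2N)$. Since $\log(2N)\geq\log2>\frac23$, we have $k\le3\log(2N)$. So it is enough to prove that
\begin{equation}\label{eq:goal}
\big|\tr\Omega^{m/p}\big|\le m!\,\lambda^m\,(e^9k/m)^{m/4}.
\end{equation}
If $k\geq m$ this follows from \eqref{eq:naive}, because $|\tr\Omega^{m/p}|\le N\,m!\,\lambda^m$ and $N\le2^m\le e^{9m/4}$.

Now assume that $k<m$ and let $q=\lceil m/k\rceil$, so that $2\le q\le2m/k$. Write $m=k_1+\dots+k_q$ with $k_1=\dots=k_{q-1}=k$ and $0<k_q\le k$. Each $k_j$ is a multiple of $p$. Let $B^j=\Omega^{k_j/p}$, which we regard as a matrix of scalar $k_j$-forms $B^j_{ab}$, and let $M^j$ be the matrix of nonnegative numbers
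\[
M^j_{ab}=\sqrt2\,(em/k_j)^{k_j/4}\,|B^j_{ab}| .
\]
Applying Lemma \ref{lem:wedge} repeatedly, starting with $\beta=1$, we get
\begin{equation}\label{eq:blocks}
\big|\tr\Omega^{m/p}\big|\le\sum_{a_1,\dots,a_q}\big|B^1_{a_1a_2}\wedge B^2_{a_2a_3}\wedge\dots\wedge B^q_{a_qa_1}\big|\le\tr(M^1\cdots M^q)\le\prod_{j=1}^q\|M^j\|_{HS}.
\end{equation}
Here $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm, and the last step uses $q\geq2$.

Next we bound these norms. By \eqref{eq:naive},
\[
\sum_{a,b}|B^j_{ab}|^2=\sum_{|I|=k_j}\|B^j(e_I)\|_{HS}^2\le N\binom m{k_j}(k_j!)^2\lambda^{2k_j}\le N\,(mk_j)^{k_j}\lambda^{2k_j},
\]
and therefore
\[
\|M^j\|_{HS}\le\sqrt{2N}\,(em^3k_j)^{k_j/4}\lambda^{k_j}\le\sqrt{2N}\,(em^3k)^{k_j/4}\lambda^{k_j}.
\]
Substituting this in \eqref{eq:blocks} gives
\[
\big|\tr\Omega^{m/p}\big|\le(2N)^{q/2}\,m^m\,(ek/m)^{m/4}\,\lambda^m .
\]
Finally, $(2N)^{q/2}\le(2N)^{m/k}\le e^m$ by the choice of $k$, and $m^m\le e^m\,m!$. This proves \eqref{eq:goal}.
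\end{proof}

\subsection{Characteristic numbers}

We now integrate the pointwise estimate.

\begin{theorem}\label{theo:numbers}
Let $N\le2^{2n-1}$ and $u=n/\log(2N)$.
\begin{enumerate}
\item If $E$ is a Hermitian bundle of rank at most $N$ with a unitary connection over a closed oriented Riemannian manifold $M^{2n}$, then
\[
|\ch_n(E)|\le\frac{2}{\vol(S^{2n})}\Big(\frac{C_0}{2u}\Big)^{n/2}\int_M\|R\|^n .
\]
\item If $g\colon S^{2n-1}\to\GL(N,\C)$ is smooth, then
\[
|\deg g|\le\frac{2^{1-n}}{\vol(S^{2n-1})}\Big(\frac{C_0}{u}\Big)^{(2n-1)/4}\int_{S^{2n-1}}\|g^{-1}dg\|^{2n-1}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For the first claim, apply Theorem \ref{theo:trace} at each point with $\Omega=R$, $p=2$ and $m=2n$, and use $\vol(S^{2n})=2(4\pi)^nn!/(2n)!$. For the second, apply it with $\Omega=g^{-1}dg$, $p=1$ and $m=2n-1\geq n$, and use \eqref{eq:degree} together with $\vol(S^{2n-1})=2\pi^n/(n-1)!$.
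\end{proof}

\begin{corollary}\label{cor:lower}
Let $N\le 2^{2n-1}$ and $u=n/\log(2N)$. If $E\to S^{2n}$ has rank at most $N$ and $\ch_n(E)\ne0$, then every unitary connection on $E$ satisfies $\sup\|R\|\geq u^{1/2}/250$. If $g\colon S^{2n-1}\to\GL(N,\C)$ is smooth and $\deg g\ne0$, then $\sup\|g^{-1}dg\|\geq u^{1/4}/13$.
\end{corollary}

\begin{proof}
By Theorem \ref{theo:bott}, the left hand sides in Theorem \ref{theo:numbers} are at least $1$. So $\sup\|R\|\geq\frac12(2u/C_0)^{1/2}$ and $\sup\|g^{-1}dg\|\geq(u/C_0)^{1/4}$. It remains to note that $2C_0<250^2$ and $C_0<13^4$.
\end{proof}

\section{Upper bounds}

In this section we construct representatives of the Bott class in all intermediate ranks. We start with the smallest possible rank.

\subsection{A generator of polynomial Lipschitz constant}

As in Toda's work \cite{Toda}, our generator factors through the suspension of a complex projective space. Geometrically, it is supported in a tube around a hypersurface $(S^2)^{n-1}\subset\R^{2n-1}$. If the factors of this hypersurface were added one at a time, the tube would be exponentially thin. We arrange them instead along a balanced tree, as Gromov does to embed tori with polynomially large focal radius \cite{Gromov18}.

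First we need a map from the hypersurface to projective space. Identify the unit sphere $S^2$ with $\C P^1$, and give $\Sym^d\C^2\cong\C^{d+1}$ the norm induced from $(\C^2)^{\otimes d}$. If $z_1,\dots,z_d\in S^2$ are represented by unit vectors $\ell_1,\dots,\ell_d\in\C^2$, let $P(z_1,\dots,z_d)$ be the orthogonal projection of $\Sym^d\C^2$ onto the line spanned by the product $\ell_1\cdots\ell_d$.

\begin{lemma}\label{lem:projection}
Along any curve in $(S^2)^d$ we have $\|\dot P\|\le\frac12\sqrt d\,\sum_j|\dot z_j|$.
\end{lemma}

\begin{proof}
For $\ell\in\C^2$ and $Q\in\Sym^{d-1}\C^2$ we have
\begin{equation}\label{eq:bombieri}
d^{-1/2}|\ell|\,|Q|\le|\ell Q|\le|\ell|\,|Q| ,
\end{equation}
which is the simplest case of Bombieri's inequality \cite{BBEM}. Indeed, by unitary invariance we may take $\ell=e_1$. The monomials are orthogonal and $|e_1^ae_2^b|^2=a!\,b!/(a+b)!$, so for $a+b=d-1$ multiplication by $e_1$ scales the squared norm of $e_1^ae_2^b$ by $(a+1)/d\in[1/d,1]$.

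Lift the curves $z_j$ horizontally to unit vectors $\ell_j$, so that $|\dot\ell_j|=\frac12|\dot z_j|$. Put $\xi=\ell_1\cdots\ell_d$ and $Q_j=\prod_{i\neq j}\ell_i$. By \eqref{eq:bombieri},
\[
|\dot\xi|\le\sum_j|\dot\ell_j|\,|Q_j|\le\sqrt d\,|\xi|\sum_j|\dot\ell_j| .
\]
The lemma follows because the projection onto $\C\xi$ satisfies $\|\dot P\|\le|\dot\xi|/|\xi|$.
\end{proof}

\begin{theorem}\label{theo:generator}
For every $n\geq1$ there is a smooth map $S^{2n-1}\to\U(n)$ of degree $\pm1$ which is $80n^2$-Lipschitz.
\end{theorem}

\begin{proof}
For $n=1$ take the identity. Now let $n\geq2$ and $d=n-1$.

\emph{The tube.} Start with a single vertex and, $d$ times, attach three children to a leaf of least depth. The resulting rooted tree has $d$ internal vertices and $2n-1$ leaves. Its depth $D$ satisfies $3^{D-1}<2n-1$, so $3^D<6n$. Label the leaves by the coordinates of $\R^{2n-1}$.

We attach a function $t_\nu$ on $\R^{2n-1}$ to each vertex $\nu$. For a leaf, $t_\nu$ is the corresponding coordinate. For an internal vertex with children $\nu_1,\nu_2,\nu_3$ we put
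\[
y_\nu=(t_{\nu_1},t_{\nu_2},t_{\nu_3}),\qquad t_\nu=3|y_\nu|-2 .
\]
Let $\mathcal U$ be the open set where $\frac13<|y_\nu|<1$ for all internal $\nu$. On $\mathcal U$ put $z_\nu=y_\nu/|y_\nu|$, and let $t$ be the function attached to the root. Then
\[
(z,t)\colon\mathcal U\longrightarrow(S^2)^d\times(-1,1)
\]
is a diffeomorphism. Its inverse is computed from the root downwards by $y_\nu=\frac13(t_\nu+2)z_\nu$, since for $t_\nu\in(-1,1)$ this vector has length in $(\frac13,1)$ and so has coordinates in $(-1,1)$. In particular $\mathcal U\subset(-1,1)^{2n-1}$.

Let $v\in\R^{2n-1}$, and let $v_\nu$ be its component along the leaves below $\nu$. On $\mathcal U$, both $|dt_\nu(v)|$ and $|dz_\nu(v)|$ are at most $3|dy_\nu(v)|$. By induction from the leaves, they are therefore at most $3^{D-j}|v_\nu|$ when $\nu$ has depth $j$. There are at most $3^j$ vertices of depth $j$ and their sets of leaves are disjoint, so the sum of the $|v_\nu|$ over these vertices is at most $3^{j/2}|v|$. Consequently
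\begin{equation}\label{eq:tube}
|dt(v)|\le3^D|v|,\qquad\sum_\nu|dz_\nu(v)|\le3^D|v|\sum_{j\geq0}3^{-j/2}\le\tfrac52\,3^D|v| .
\end{equation}

\emph{The map.} Choose a smooth function $\chi\colon(-1,1)\to[0,1]$ equal to $0$ near $-1$ and to $1$ near $1$, with $0\le\chi'\le1$. Put $w=e^{2\pi i\chi(t)}$ and
\[
f=1+(w-1)P(z)\colon\mathcal U\longrightarrow\U(n).
\]
This map equals $1$ outside a compact subset of $\mathcal U$, so it extends smoothly by $1$ to $\R^{2n-1}$. By Lemma \ref{lem:projection} and \eqref{eq:tube},
\[
\|df(v)\|\le2\pi|dt(v)|+2\|dP(v)\|\le\big(2\pi+\tfrac52\sqrt n\big)3^D|v|\le54\,n^{3/2}|v| .
\]
For $(x',x_{2n})\in S^{2n-1}$, let $g(x',x_{2n})=f(\sqrt{2n}\,x')$ if $x_{2n}\geq0$, and let $g=1$ otherwise. Since $f=1$ outside the ball of radius $\sqrt{2n-1}$, the map $g$ is smooth. Its Lipschitz constant is at most $54\sqrt2\,n^2<80n^2$.

\emph{The degree.} We compute \eqref{eq:degree} on $(S^2)^d\times(-1,1)$. There we have
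\[
f^{-1}df=P\,\frac{dw}{w}+\eta,\qquad\eta=(w-1)(1-P)\,dP+(1-w^{-1})P\,dP .
\]
The form $\eta$ involves only the directions of $(S^2)^d$ and exchanges the image and the kernel of $P$. Moreover $P\eta^2=(w-2+w^{-1})R$, where $R=P\,dP\wedge dP$ is the curvature of the line bundle $\mathcal L=\operatorname{im}P$. By cyclicity of the trace,
\[
\tr(f^{-1}df)^{2d+1}=(2d+1)\,(w-2+w^{-1})^d\,\frac{dw}{w}\wedge\tr R^d .
\]
Since $\oint(w-2+w^{-1})^d\,dw/w=2\pi i\,(-1)^d\binom{2d}d$, we obtain $\deg g=\pm\ch_d(\mathcal L)$. The bundle $\mathcal L$ is the exterior tensor product of the $d$ tautological line bundles, so $\ch_d(\mathcal L)=\pm1$.
\end{proof}

\subsection{Joins}

The K-theory product of \cite{ABS} increases the dimension of the sphere at no cost in the Lipschitz constant.

\begin{lemma}\label{lem:join}
Let $L\geq1$, and for $j=1,\dots,q$ let $g_j\colon S^{2n_j-1}\to\U(N_j)$ be a smooth $L$-Lipschitz map of degree $\pm1$. Put $n=\sum n_j$ and $N'=\frac12\prod_j(2N_j)$. Then there is an $L$-Lipschitz map $S^{2n-1}\to\U(N')$ of degree $\pm1$.
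\end{lemma}

\begin{proof}
Extend $g_j$ to $\R^{2n_j}$ by $G_j(x)=|x|\,g_j(x/|x|)$. For $x\ne0$ write $v=a\,x/|x|+v'$ with $v'\perp x$. Then $dG_j(v)=g_j\cdot(a+\theta_j(v'))$, where $\theta_j=g_j^{-1}dg_j$ and both factors are evaluated at $x/|x|$. Since $\theta_j(v')$ is skew-adjoint,
\[
\|dG_j(v)\|^2=a^2+\|\theta_j(v')\|^2\le L^2|v|^2 .
\]
So $G_j$ is $L$-Lipschitz on $\R^{2n_j}$. The same holds for the odd self-adjoint operator
\[
D_j=\begin{pmatrix}0&G_j^*\\ G_j&0\end{pmatrix}
\]
on $V_j=\C^{N_j}\oplus\C^{N_j}$, which satisfies $D_j(x)^2=|x|^2$.

Let $V=V^+\oplus V^-$ be the graded tensor product of the $V_j$, so that $\dim V^\pm=N'$, and let $\mathcal D(x_1,\dots,x_q)=\sum_jD_j(x_j)$. Odd operators on different factors anticommute. Hence $\mathcal D(x)^2=|x|^2$ and
\[
\|\mathcal D(x)-\mathcal D(y)\|^2=\Big\|\sum_j\big(D_j(x_j)-D_j(y_j)\big)^2\Big\|\le L^2|x-y|^2 .
\]
So on the unit sphere $\mathcal D\colon V^+\to V^-$ is an $L$-Lipschitz family of unitary maps. It represents the exterior product of the classes $[G_j]\in K(\R^{2n_j})$ \cite{ABS}, and its degree is $\pm1$ by Theorem \ref{theo:bott}.
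\end{proof}

\subsection{The two-sided estimate}

We can now put the two directions together.

\begin{theorem}\label{theo:main}
Let $n\le N\le2^{n-1}$ and $u=n/\log(2N)$. Then
\[
\tfrac1{13}\,u^{1/4}\le\Lip(n,N)\le6500\,u^2\log^2(2u)
\]
and
\[
\tfrac1{250}\,u^{1/2}\le\kappa(n,N)\le10^8\,u^4\log^4(2u).
\]
Moreover, the upper bounds are met by representatives of the generator of $\pi_{2n-1}(\U(N))$.
\end{theorem}

\begin{proof}
The lower bounds are Corollary \ref{cor:lower}, since $\|g^{-1}dg\|=\|dg\|$ for unitary $g$.

For the upper bounds, note that $u\geq1/\log2$, so $\mu=\log(2u)\geq1$. Let $b=\lceil8u\mu\rceil\le9u\mu$. Then $\log(2b)\le\log9+\mu+\log\mu\le4\mu$, so
\begin{equation}\label{eq:block size}
b\geq2u\log(2b).
\end{equation}
If $b\geq n$, Theorem \ref{theo:generator} gives a generator in $\U(n)\subset\U(N)$ which is $80b^2$-Lipschitz. If $b<n$, write $n=n_1+\dots+n_q$ with $1\le n_j\le b$ and $q=\lceil n/b\rceil\le2n/b$. Apply Lemma \ref{lem:join} to the maps $S^{2n_j-1}\to\U(n_j)$ of Theorem \ref{theo:generator}. This gives an $80b^2$-Lipschitz map of degree $\pm1$ to $\U(N')$, and by \eqref{eq:block size}
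\[
\log(2N')\le q\log(2b)\le\frac{2n\log(2b)}{b}\le\frac nu=\log(2N).
\]
In both cases we obtain a generator of $\pi_{2n-1}(\U(N))$ with Lipschitz constant at most $80b^2\le6480\,u^2\mu^2$. After smoothing, it is $L$-Lipschitz with $L=6500\,u^2\mu^2$. Lemma \ref{lem:clutching} then gives a connection on the corresponding bundle with $\|R\|\le2L^2\le10^8u^4\mu^4$.
\end{proof}

\begin{corollary}\label{cor:dichotomy}
For a sequence of ranks $N_n\geq n$, the following are equivalent:
\begin{enumerate}
\item $\liminf_{n\to\infty}\frac1n\log N_n>0$;
\item there are noncontractible maps $S^{2n-1}\to\U(N_n)$ with uniformly bounded Lipschitz constants;
\item there are nontrivial bundles of rank $N_n$ over $S^{2n}$ with uniformly bounded curvature, that is, the K-area of $S^{2n}$ in rank $N_n$ stays bounded away from zero.
\end{enumerate}
\end{corollary}

\begin{proof}
By Example \ref{ex:spinors}, replacing $N_n$ by $\min(N_n,2^{n-1})$ changes none of the three conditions. After this replacement the first condition says that $n/\log(2N_n)$ is bounded, and Theorem \ref{theo:main} applies.
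\end{proof}

\section{Examples}

We finish by looking at particular ranks and at two other settings in which the estimates apply.

\subsection{Particular ranks}

\begin{example}[The smallest rank]
For $N=n$, the first column of a map $g\colon S^{2n-1}\to\U(n)$ is a self-map of $S^{2n-1}$ of degree $\pm(n-1)!\deg g$ \cite{Bott58}. Together with Theorem \ref{theo:generator}, this gives
\[
\big((n-1)!\big)^{1/(2n-1)}\le\Lip(n,n)\le80n^2 .
\]
The left hand side is asymptotic to $\sqrt{n/e}$, so at this end of the range the exponent $\frac14$ of Theorem \ref{theo:main} is not optimal. We do not know whether it can be replaced by $\frac12$ throughout.
\end{example}

\begin{example}[Intermediate ranks]
If $N=n^a$ for a fixed integer $a\geq1$, every nontrivial bundle of rank $N$ over $S^{2n}$ has curvature at least of order $(n/\log n)^{1/2}$ at some point. If $N=\lceil\exp(n^a)\rceil$ with $0<a<1$ and $n$ is large, then up to constant factors $\Lip(n,N)$ lies between $n^{(1-a)/4}$ and $n^{2(1-a)}\log^2n$. In both cases the Chern--Weil inequality $2N\kappa^n\geq1$ gives a lower bound smaller than $1$ for the curvature.
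\end{example}

\subsection{Polynomial maps}

By the Hurwitz--Radon theorem, a real linear map $g$ from $\R^{2n}$ to $N\times N$ complex matrices which is unitary on the unit sphere exists only if $2^{n-1}$ divides $N$ (see \cite{ABS}). On the other hand, Suslin's completions of unimodular rows \cite{Suslin} give noncontractible polynomial maps $S^{2n-1}\to\GL(n,\C)$. The next example shows that exponential size persists in every fixed degree, as long as the matrices are well conditioned.

\begin{example}
Let $g\colon S^{2n-1}\to\GL(N,\C)$ satisfy $\deg g\ne0$, and suppose that its entries are polynomials of degree at most $\delta$ in the real coordinates. Put $K=\sup\|g\|\cdot\sup\|g^{-1}\|$. Along a great circle, each matrix coefficient of $g$ is a trigonometric polynomial of degree at most $\delta$, so Bernstein's inequality gives $\|g^{-1}dg\|\le\delta K$. If $N\le2^{n-1}$, Corollary \ref{cor:lower} yields
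\[
2N\geq\exp\Big(\frac{n}{(13\,\delta K)^4}\Big).
\]
This also holds for $N>2^{n-1}$, because $\delta K\geq1$. For unitary maps $K=1$, so noncontractible polynomial maps $S^{2n-1}\to\U(N)$ of a fixed degree, with $N\geq n$, have size exponential in $n$.
\end{example}

\subsection{Gapped families of Hermitian matrices}

\begin{example}
Let $H$ be a smooth family of $N\times N$ Hermitian matrices over $S^{2n}$ with no eigenvalue in $(-1,1)$, and suppose that $\|dH\|\le L$, where $L\geq1$. The projection $P$ onto the negative eigenspaces satisfies
\[
dP=\frac1{2\pi}\int_{\R}(H-is)^{-1}\,dH\,(H-is)^{-1}\,ds,
\]
so $\|dP\|\le L/2$. The curvature $P\,dP\wedge dP$ of the negative eigenbundle therefore has norm at most $L^2/2$. If the top Chern number of this bundle is nonzero, then Corollary \ref{cor:lower} gives, as in the previous example,
\[
2N\geq\exp\Big(\frac{n}{125^2L^4}\Big).
\]
So a family whose variation is bounded relative to its spectral gap can have a nonzero $n$th Chern number only if the matrices have size exponential in $n$.
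\end{example}

\begin{thebibliography}{99}

\bibitem{ACKK} E.~R. Anschuetz, C.-F. Chen, B.~T. Kiani and R.~King, \emph{Strongly interacting fermions are non-trivial yet non-glassy}, arXiv:2408.15699.

\bibitem{ABS} M.~F. Atiyah, R.~Bott and A.~Shapiro, \emph{Clifford modules}, Topology \textbf{3} (1964), suppl.~1, 3--38.

\bibitem{BBEM} B.~Beauzamy, E.~Bombieri, P.~Enflo and H.~L. Montgomery, \emph{Products of polynomials in many variables}, J. Number Theory \textbf{36} (1990), 219--245.

\bibitem{Bott58} R.~Bott, \emph{The space of loops on a Lie group}, Michigan Math. J. \textbf{5} (1958), 35--61.

\bibitem{Bott59} R.~Bott, \emph{The stable homotopy of the classical groups}, Ann. of Math. (2) \textbf{70} (1959), 313--337.

\bibitem{BS} R.~Bott and R.~Seeley, \emph{Some remarks on the paper of Callias}, Comm. Math. Phys. \textbf{62} (1978), 235--245.

\bibitem{BEM} P.~Bouwknegt, J.~Evslin and V.~Mathai, \emph{T-duality: topology change from $H$-flux}, Comm. Math. Phys. \textbf{249} (2004), 383--415.

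\bibitem{Bravyi} S.~Bravyi, \emph{Lagrangian representation for fermionic linear optics}, Quantum Inf. Comput. \textbf{5} (2005), 216--238.

\bibitem{Cav} G.~R. Cavalcanti, \emph{T-duality for transgressive fibrations}, arXiv preprint, 2025.

\bibitem{Gromov96} M.~Gromov, \emph{Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, in: Functional analysis on the eve of the 21st century, Vol.~II, Progr. Math. \textbf{132}, Birkh\"auser, 1996, 1--213.

\bibitem{Gromov18} M.~Gromov, \emph{Metric inequalities with scalar curvature}, Geom. Funct. Anal. \textbf{28} (2018), 645--726.

\bibitem{GL80} M.~Gromov and H.~B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group.~I}, Ann. of Math. (2) \textbf{111} (1980), 209--230.

\bibitem{HO} M.~B. Hastings and R.~O'Donnell, \emph{Optimizing strongly interacting fermionic Hamiltonians}, Proceedings of the 54th ACM Symposium on Theory of Computing, 2022, 776--789.

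\bibitem{Linz} W.~Linz, \emph{$L$-systems and the Lov\'asz number}, arXiv:2402.05818.

\bibitem{Llarull} M.~Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. \textbf{310} (1998), 55--71.

\bibitem{PR} T.~P\"uttmann and A.~Rigas, \emph{Presentations of the first homotopy groups of the unitary groups}, Comment. Math. Helv. \textbf{78} (2003), 648--662.

\bibitem{Rains} E.~M. Rains, \emph{Quantum shadow enumerators}, IEEE Trans. Inform. Theory \textbf{45} (1999), 2361--2366.

\bibitem{Suslin} A.~A. Suslin, \emph{On stably free modules}, Math. USSR Sb. \textbf{31} (1977), 479--491.

\bibitem{Toda} H.~Toda, \emph{A topological proof of theorems of Bott and Borel--Hirzebruch for homotopy groups of unitary groups}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. \textbf{32} (1959), 103--119.

\bibitem{Yang} C.~N. Yang, \emph{Concept of off-diagonal long-range order and the quantum phases of liquid He and of superconductors}, Rev. Modern Phys. \textbf{34} (1962), 694--704.

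\end{thebibliography}

\end{document}
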